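\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\def\Pb{\mathbb{P}}
\def\Eb{\mathbb{E}}
\def\Rb{\mathbb{R}}
\def\Zb{\mathbb{Z}}
\def\Pr{\mathbf{P}}
\def\Er{\mathbf{E}}
\def\Ph{\widehat{\mathbb{P}}}
\def\Eh{\widehat{\mathbb{E}}}
\def\Cc{\mathcal{C}}
\def\Dc{\mathcal{D}}
\def\Ec{\mathcal{E}}
\def\Fc{\mathcal{F}}
\def\Gc{\mathcal{G}}
\def\Ic{\mathcal{I}}
\def\Kc{\mathcal{K}}
\def\Tc{\mathcal{T}}
\def\Wc{\mathcal{W}}
\def\Yc{\mathcal{Y}}
\def\BK{\mathcal{BK}}
\def\cc{\mathsf{c}}
\def\ind{\mathbf{1}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}[lem]{Proposition}
\newtheorem{cly}[lem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title{Regularity of the velocity for biased random walks\\ on supercritical percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
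\maketitle

\begin{abstract}
We prove that the velocity of the biased random walk on the supercritical percolation cluster of $\Zb^d$ is an infinitely differentiable function of the bias throughout the ballistic phase, for every $d\geq2$ and $p>p_c$.
This includes the range of biases for which the central limit theorem fails.
The asymptotic direction of the walk is shown to be smooth at every non-zero bias.
In two dimensions we also prove the conjecture of Fribergh and Hammond that the velocity vanishes at the critical bias, and deduce that the phase transition is continuous.
\end{abstract}

\let\thefootnote\relax\footnote{\textit{MSC2020 subject classifications:} Primary 60K37; secondary 60K35, 82B43.}

\section{Introduction}\label{Int}
This paper concerns the way in which the velocity of a biased random walk on the infinite percolation cluster of $\Zb^d$ depends on the bias. Barma and Dhar \cite{badh} predicted that a strong bias holds the walk in dead ends for long enough to make its velocity zero. Ballistic and sub-ballistic phases were established in \cite{begape} and \cite{sz}, and it is proved in \cite{frha} that a single critical strength $\lambda_c$ separates them. The fluctuations are Gaussian below $\lambda_c/2$ (see \cite{frha}) and anomalous between $\lambda_c/2$ and $\lambda_c$ (see \cite{bocr}). A survey is given in \cite{arfr}. Two basic questions about the velocity were left open by these works. The first is whether it is a regular function of the bias; as noted in \cite{gamemu}, even continuity had not been established. The second is its value at $\lambda_c$, which is conjectured in \cite{frha} to be zero. We answer the first question throughout the ballistic phase in every dimension, and the second in the plane.

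Both questions have been studied in simpler models. For a percolation model on the ladder, the speed is shown in \cite{gamemu} to be continuous, and to be differentiable below $\lambda_c/2$; the critical walk is studied in \cite{lume}. On supercritical Galton-Watson trees the critical speed is zero by \cite{lypepe}, and differentiability is proved in \cite{boto} for those biases at which the walk obeys a central limit theorem. Differentiability for uniformly elliptic conductances on $\Zb^d$ is proved in \cite{begana}. These proofs of differentiability identify the derivative with a covariance in a central limit theorem. They therefore need a second moment of the regeneration times and do not reach the anomalous part of the ballistic phase. Finite connections, which model the traps, have recently been analysed in detail in \cite{aokh} and \cite{frha2}; we do not use these results.

Our starting point is Bowditch's treatment \cite{bo} of the walk on a subcritical Galton-Watson tree conditioned to survive. There the motion is split into an embedded walk, which regenerates, and a sequence of sojourns in traps. Only the quenched mean of a sojourn enters the speed, and reversibility expresses this mean as a sum of powers of the bias with positive coefficients. The speed turns out to be a rational function of the bias. It has no singularity where the central limit theorem fails, and it vanishes exactly when the sum ceases to be integrable.

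On $\Zb^d$ there is no backbone with independent traps attached. In its place we use a \emph{skeleton}, which records the discovery of new vertices and the failure of attempts to regenerate, and we integrate out all the time spent between these events. The probability of a skeleton and its mean duration are rational functions of the conductances which involve no subtractions. Differentiating them costs a power of the \emph{spatial} size of the skeleton, however long the walk remains trapped. This is why a first moment of the regeneration time, with a little to spare, gives derivatives of all orders.

We now define the model. Fix $d\geq 2$ and $p\in(p_c(\Zb^d),1)$. Let $\Pr$ be the law of Bernoulli bond percolation $\omega$ with parameter $p$, let $\Cc_\infty$ be the infinite cluster and put $\Ic:=\{0\in\Cc_\infty\}$. For a bias $\ell\in\Rb^d\setminus\{0\}$ and neighbours $x\sim y$ set
\[\cc(x,y):=e^{\ell\cdot(x+y)}\ind_{\{\{x,y\}\text{ is open}\}},\qquad \pi(x):=\sum_{y\sim x}\cc(x,y).\]
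Under the quenched law $P^\omega_x$ the walk $X$ starts at $x$ and moves from $y$ to $z$ with probability $\cc(y,z)/\pi(y)$; it stays put at an isolated vertex. We write $\Pb$ for the joint law of $\omega$ and the walk started at $0$, \emph{without} conditioning on $\Ic$. The dependence of these laws on $\ell$ is suppressed. By \cite{sz}, $X_n/n$ converges almost surely on $\Ic$ to a deterministic velocity $v(\ell)$.

For a unit vector $e$ and $x\in\Cc_\infty$ let $\BK_e(x)$ be the infimum, over infinite self-avoiding open paths $(x_n)$ from $x$, of $\sup_n(x-x_n)\cdot e$. We use the following results of \cite[Section 1.2]{frha}. There is $\lambda_c(e)\in(0,\infty)$ such that
\begin{equation}\label{BKtail}
\lim_{n\to\infty}n^{-1}\log\Pr(\BK_e(0)>n\mid\Ic)=-2\lambda_c(e).
\end{equation}
Write $\gamma(\ell):=\lambda_c(\ell/|\ell|)/|\ell|$. Then $v(\ell)\neq0$ if $\gamma(\ell)>1$ and $v(\ell)=0$ if $\gamma(\ell)<1$. If $\gamma(\ell)>2$, an invariance principle holds under $\Pb(\cdot\mid\Ic)$; we denote its covariance matrix by $\Upsilon(\ell)$.

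In Section \ref{Spa} we show that the walk stays in a cone, with exponential estimates which are locally uniform in $\ell$. Box exit estimates for a fixed bias are proved in \cite{frha}. Uniformity is essential here, so we give a direct proof using exponential weights. In Section \ref{Reg} we deduce uniform moment bounds for a regeneration structure which is common to all nearby biases. We also see there that $X_n/|X_n|$ converges on $\Ic$ to a deterministic direction $\vartheta(\ell)$.

In Section \ref{Smo} we prove our first main result, Theorem \ref{Smooth}. It states that
\[v\in C^\infty(\{\gamma>1\}),\qquad \Upsilon\in C^\infty(\{\gamma>2\}),\qquad \vartheta\in C^\infty(\Rb^d\setminus\{0\}),\]
and that the derivatives of order $k$ are locally bounded by $C^{k+1}(k!)^{2d+2}$. In particular, the velocity has no singularity at $\lambda_c/2$ and the direction has none at $\lambda_c$. In Corollary \ref{Cont} we show that $v$ is continuous at a critical bias if and only if it vanishes there.

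In Section \ref{Pla} we prove our second main result, Theorem \ref{Crit}: if $d=2$ then
\[v(\ell)=0\quad\text{whenever }\gamma(\ell)=1,\]
and $v$ is continuous on $\Rb^2\setminus\{0\}$. We do not treat the critical bias for $d\geq3$, the rate at which $v$ vanishes, or the point $\ell=0$.

\section{Uniform spatial estimates}\label{Spa}
Throughout the paper we fix $\ell_0\neq0$ and call $h(x):=\ell_0\cdot x$ the \emph{height} of $x$. By symmetry we may assume that $h(e_1)=\max_i|h(e_i)|$ and $h(e_2)\geq0$. Let $U$ be a closed ball centred at $\ell_0$ on which $\ell\cdot e_1$ and $\ell\cdot(e_1+e_2)$ are positive. We will decrease its radius finitely many times. Constants $C,c>0$ may depend on $d$, $p$ and $\ell_0$, but not on $\ell\in U$. We write $|\cdot|$ for the Euclidean norm and $\Vert\cdot\Vert$ for the supremum norm. Standard facts about electrical networks can be found in \cite[Chapter 2]{lype}.

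As in \cite{frha}, we first separate the cluster into traps and a region from which escape is easy. For $i\in\Zb^d$ let $\Lambda_i:=Ki+\{0,\dots,K-1\}^d$. Call a vertex \emph{long} if an open path joins it to a vertex at $\Vert\cdot\Vert$-distance $K$. Call $i$ \emph{regular} if $\Lambda_i$ contains a long vertex and all long vertices of $\bigcup_{\Vert j-i\Vert\leq1}\Lambda_j$ are joined by open paths inside $\bigcup_{\Vert j-i\Vert\leq2}\Lambda_j$. This event depends only on the edges in the latter set. Its probability tends to $1$ as $K\to\infty$, by local uniqueness of large clusters (see \cite{pepi} and \cite[Section 7.4]{gr}).

Call $i$, and also $\Lambda_i$, \emph{alive} if $i$ is the first site of an infinite sequence of regular sites whose increments lie in $\{e_1,e_1+e_2\}$. Otherwise call it \emph{dead}. Let $\psi(i)$ be the least number of alive sites on a path from $0$ to $i$ whose steps have $\Vert\cdot\Vert$-norm one.

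\begin{lem}\label{Peierls}
If $K$ is large then, for some $\kappa>0$ and all $i$, we have $\Pr(\psi(i)\leq\kappa\Vert i\Vert)\leq Ce^{-c\Vert i\Vert}$.
\begin{proof}
Suppose that $j$ is dead. Let $\Dc$ be the set of endpoints of paths from $j$ with increments in $\{e_1,e_1+e_2\}$ all of whose sites, except possibly the last, are regular. This is a finite connected subset of the planar lattice through $j$ with basis $e_1,e_1+e_2$. Its outer boundary is a dual circuit around $j$, of length $m$ say. Half of the edges of this circuit separate a site $j'$ inside it from a site $j'+e_1$ or $j'+e_1+e_2$ outside it, and no such $j'$ is regular. The circuit thus specifies at least $m/4$ irregular sites.

Let $E(j,m)$ be the event that some circuit of length $m$ around $j$ has this property. There are at most $m3^m$ circuits, and regularity is independent at distinct sites which are congruent modulo $5$. Hence $\Pr(E(j,m))\leq\eta^m$, where $\eta\to0$ as $K\to\infty$. Moreover, $E(j,m)$ depends only on the boxes indexed by the $\Vert\cdot\Vert$-ball of radius $3m$ about $j$.

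Now consider a path from $0$ to $i$ with at most $\kappa\Vert i\Vert$ alive sites, where $\kappa\leq1/2$. Attach such a ball to each dead site. By Vitali's covering lemma there is a disjoint subfamily whose triples cover the dead sites of the path. Regard each alive site as a ball with $m=0$. From this cover we extract a chain of distinct pairs $(j_1,m_1),\dots,(j_k,m_k)$ such that
\[\Vert j_1\Vert\leq9m_1,\qquad\Vert j_{r+1}-j_r\Vert\leq9m_r+9m_{r+1}+1,\qquad\Vert i-j_k\Vert\leq9m_k.\]
The number $k_0$ of indices with $m_r=0$ is at most $\kappa\Vert i\Vert$. Since $\Vert i\Vert\leq19\sum m_r+k_0$, we have $\sum m_r\geq\Vert i\Vert/38$.

Given $(m_r)$, there are at most $\prod_rC_0(1+m_r)^{2d}$ choices of the centres, where $C_0=C_0(d)\geq1$. The events $E(j_r,m_r)$ with $m_r\geq1$ are independent. We multiply each term of the union bound by $(4C_0)^{\kappa\Vert i\Vert-k_0}e^{\sum m_r-\Vert i\Vert/38}\geq1$ and obtain
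\[\Pr(\psi(i)\leq\kappa\Vert i\Vert)\leq(4C_0)^{\kappa\Vert i\Vert}e^{-\Vert i\Vert/38}\sum_{k\geq1}\Big(\frac14+C_0\sum_{m\geq1}(1+m)^{2d}(e\eta)^m\Big)^k.\]
Choose $K$ so that the bracket is at most $1/2$, and then choose $\kappa$ small.
\end{proof}
\end{lem}

We fix such a $K$ and, from now on, write $\psi(x)$ for the value of $\psi$ at the index of the box containing the vertex $x$. Let $\rho(x)$ be the least integer $r\geq1$ such that every lattice path from $x$ visits an alive box before it leaves the Euclidean ball of radius $r$ about $x$. By Lemma \ref{Peierls} and union bounds, with a smaller value of $\kappa$,
\begin{equation}\label{psirho}
\Pr\big(\psi(y)<\kappa|y|\text{ for some }|y|\geq r\big)\leq Ce^{-cr},\qquad\Pr(\rho(x)>r)\leq Ce^{-cr}.
\end{equation}

Let $G(x,y)$ be the quenched expected number of visits to $y$ from $x$. Put $g(x,y):=G(x,y)/\pi(y)$, so that $g(x,x)$ is the effective resistance from $x$ to infinity. Write $\Ec(f):=\sum_{\{x,y\}}\cc(x,y)(f(x)-f(y))^2$. Let $\Gc$ be the set of vertices of $\Cc_\infty$ which lie in an alive box or are joined by an open edge to a vertex in one. The next lemma gives a Hardy inequality on $\Gc$ and bounds the time spent at any vertex.

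\begin{lem}\label{Hardy}
For every finitely supported $f$,
\begin{equation}\label{HardyIn}
\sum_{x\in\Gc}\pi(x)f(x)^2\leq C\Ec(f).
\end{equation}
For $x\in\Cc_\infty$ we have $G(x,x)\leq Ce^{C\rho(x)}$. Moreover, if $1\leq q<\gamma(\ell_0)$ then $U$ can be chosen so that
\begin{equation}\label{Gmom}
\Er\left[G(x,x)^q;\,x\in\Cc_\infty\right]\leq C.
\end{equation}
\begin{proof}
Every vertex of $\Cc_\infty$ is long. Long vertices in consecutive boxes of a sequence of regular sites are joined by open paths of at most $(5K)^d$ edges. Each $x\in\Gc$ is therefore the start of an infinite open path $(x_n)$ with
\begin{equation}\label{goodpath}
w_n:=\ell\cdot(x_n-x)\geq cn-C.
\end{equation}
Write $\nabla_nf:=f(x_n)-f(x_{n+1})$, so that $f(x)=\sum_n\nabla_nf$. We have $\pi(x)\leq Ce^{-2w_n}\cc(x_n,x_{n+1})$. By the Cauchy-Schwarz inequality,
\[\pi(x)f(x)^2\leq\pi(x)\sum_ne^{-w_n}\sum_ne^{w_n}(\nabla_nf)^2\leq C\sum_ne^{-cn}\cc(x_n,x_{n+1})(\nabla_nf)^2.\]
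A given edge is the $n^{\text{th}}$ edge of the path from $x$ for at most $C(n+1)^d$ vertices $x$. Summing over $x$ gives (\ref{HardyIn}).

Now let $x\in\Cc_\infty$ and $e=\ell_0/|\ell_0|$. Take an infinite self-avoiding open path from $x$ which attains $\BK_e(x)$ to within $1$. Follow it until it first meets an alive box, which takes at most $C\rho(x)^d$ steps, and continue along a path satisfying (\ref{goodpath}). Adding the resistances along this route gives
\[G(x,x)\leq C\rho(x)^d\exp\Big(2\min\big\{|\ell|\rho(x),\;|\ell_0|\BK_e(x)+|\ell-\ell_0|\rho(x)\big\}\Big).\]
The first term of the minimum gives the second claim. The other term gives (\ref{Gmom}) for small $U$, by (\ref{BKtail}), (\ref{psirho}) and H\"older's inequality, since $2q|\ell_0|<2\lambda_c(e)$.
\end{proof}
\end{lem}

We now use the exponential weight method of Combes and Thomas \cite{coth} and Agmon \cite{ag}. The weight $\psi$ is constant across each trap, so the depth of the traps does not enter.

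\begin{prp}\label{Cone}
There is $\delta>0$ such that, for all $\ell\in U$ and $r\geq1$,
\[\Pb\big(\Ic,\;X\text{ visits some }y\text{ with }|y|\geq r\text{ and }h(y)\leq\delta|y|\big)\leq Ce^{-cr}.\]
In particular, $h(X_n)\to\infty$ almost surely on $\Ic$.
\begin{proof}
Work on $\Ic$. Let $u$ be the analogue of $g(0,\cdot)$ for the walk killed on leaving a finite set $V\ni0$. For $\varepsilon\in(0,1)$ put $f:=e^{\varepsilon\psi}u$. For neighbours $x,y$,
\begin{align*}
(f(x)-f(y))^2={}&(u(x)-u(y))\big(e^{2\varepsilon\psi(x)}u(x)-e^{2\varepsilon\psi(y)}u(y)\big)\\
&+4f(x)f(y)\sinh^2\Big(\frac{\varepsilon(\psi(x)-\psi(y))}2\Big).
\end{align*}
When multiplied by $\cc(x,y)$ and summed over edges, the first term gives $e^{2\varepsilon\psi(0)}u(0)$. We have $\psi(0)\leq1$ and $|\psi(x)-\psi(y)|\leq1$. If $\psi(x)\neq\psi(y)$ across an open edge of $\Cc_\infty$, then one of the two boxes is alive, so $x,y\in\Gc$. Hence (\ref{HardyIn}) gives
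\[\Ec(f)\leq Cu(0)+C\varepsilon^2\Ec(f).\]
Fix $\varepsilon$ small enough that $\Ec(f)\leq Cu(0)$. We have $f(y)^2\leq g(y,y)\Ec(f)$ and $g(y,y)\geq1/\pi(y)$. Letting $V\uparrow\Cc_\infty$ gives, for $y\in\Cc_\infty$,
\[P^\omega_0(X\text{ visits }y)=\frac{g(0,y)}{g(y,y)}\leq Ce^{-\varepsilon\psi(y)}\left(\frac{g(0,0)}{g(y,y)}\right)^{1/2}\leq Ce^{\ell\cdot y-\varepsilon\psi(y)}G(0,0)^{1/2}.\]

Take $\delta:=\varepsilon\kappa/4$ and let $U$ have radius at most $\delta$. Fix $a>0$. By (\ref{psirho}), outside an event of probability $Ce^{-cr}$ we have $\rho(0)\leq ar$ and $\psi(y)\geq\kappa|y|$ for all $|y|\geq r$. By Lemma \ref{Hardy}, each $y$ with $|y|\geq r$ and $h(y)\leq\delta|y|$ is then visited with probability at most $Ce^{Car-2\delta|y|}$. Choosing $a$ small and summing over $y$ proves the estimate. The last claim follows because $G(0,0)<\infty$, so that $|X_n|\to\infty$.
\end{proof}
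\end{prp}

\section{Regeneration times}\label{Reg}
We use a version of the regeneration times of \cite{szze} and \cite{sz}. They are defined using the fixed height function $h$, so the definition is the same for every $\ell\in U$.

Call a vertex a \emph{gate} if its edges in the directions $\pm e_1$ are open and its other edges are closed. A time $n\geq1$ is a \emph{candidate} if $X_n-e_1$ is a gate belonging to $\{X_0,\dots,X_{n-1}\}$ and every other vertex of this set has height less than $h(X_n-e_1)$. In particular, the walk visits a new vertex at each candidate time. The candidate $n$ is \emph{cancelled} at the first later time at which the height is less than $h(X_n)$. The candidates which are never cancelled are the regeneration times $\tau_1<\tau_2<\cdots$.

Let $\Fc_n$ be generated by $X_0,\dots,X_n$ and the states of the edges incident to $X_0,\dots,X_{n-1}$. Put
\[\Pb^0:=\Pb(\,\cdot\mid-e_1\text{ is a gate}),\qquad D:=\inf\{n:h(X_n)<0\}.\]
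A step changes the height by at most $h(e_1)$. At a candidate time $n$, the only revealed edges with an endpoint of height at least $h(X_n)$ are therefore edges of the gate. This gives the following \emph{renewal property}. Given $\Fc_n$, the walk from time $n$ until the candidate is cancelled, together with the edges it reveals, is a translate of the corresponding process under $\Pb^0$ up to time $D$.

If the cluster of the origin is finite then the walk is recurrent and every candidate is cancelled. For the same reason, $\{D=\infty\}\subset\Ic$ almost surely under $\Pb^0$. We will use that $\Pb^0\leq C\Pb$, and that the radius of a finite cluster has an exponential tail (see \cite[Section 8.4]{gr}).

\begin{lem}\label{RegTail}
The ball $U$ can be chosen so that $\Pb^0(D=\infty)\geq c$ on $U$. Moreover, $\tau_1<\infty$ almost surely on $\Ic$ and
\[\Eb\Big[\exp\Big(c\max_{n\leq\tau_1}|X_n|\Big);\,\Ic\Big]\leq C.\]
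\begin{proof}
Let $M:=\sup_{n\leq D}h(X_n)$. We first show that
\begin{equation}\label{Mtail}
\Pb^0(M\geq r,\,D<\infty)\leq Ce^{-cr}.
\end{equation}
Off $\Ic$ this follows from the tail of the cluster radius. On $\Ic$, let $x$ be the first vertex of height at least $r$ which the walk visits. By Proposition \ref{Cone}, $|x|\leq Cr$ outside an event of probability $Ce^{-cr}$. From $x$ the walk must then lose height $r$. Applying Proposition \ref{Cone} at each of the at most $Cr^d$ possible vertices $x$ gives (\ref{Mtail}).

Next take $\ell=\ell_0$. On $\Ic$ the height attains its minimum. By the Markov property and translation invariance, it follows that $\Pb(D=\infty,\,|X_n|\to\infty)>0$. Making $-e_1$ a gate alters the transition probabilities at finitely many vertices, and alters no edge inside $\{h\geq0\}$. It therefore changes the quenched law by a positive density on transient paths in $\{h\geq0\}$. Hence $\Pb^0(D=\infty)>0$ at $\ell_0$.

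The probability $\Pb^0(M\geq r)$ is a sum over finite paths of non-negative continuous functions of $\ell$, so it is lower semicontinuous. By (\ref{Mtail}) it converges to $\Pb^0(D=\infty)$ uniformly on $U$. The limit is thus lower semicontinuous, which proves the first claim.

Suppose that the walk arrives at a vertex $y$ which is strictly higher than all those visited before. None of the edges at $y+e_1$ has been revealed. So, with conditional probability at least $c$, the vertex $y+e_1$ is a gate and the next two steps are both $e_1$; this creates a candidate. Apply this at the first passages of levels spaced $4|\ell_0|$ apart. We find that, after any stopping time, the conditional probability that the running maximum of the height increases by $r$ without a new candidate is at most $Ce^{-cr}$.

Let $\sigma_1$ be the first candidate and let $\sigma_{j+1}$ be the first candidate after the cancellation of $\sigma_j$. Put $H_j:=h(X_{\sigma_j})$. By the previous paragraph, the renewal property and (\ref{Mtail}), for small $a>0$ we have on $\{\sigma_j<\infty\}$ that
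\[\Eb\big[e^{a(H_{j+1}-H_j)};\,\sigma_{j+1}<\infty\mid\Fc_{\sigma_j}\big]\leq(1+Ca)\,\Eb^0\big[e^{aM};\,D<\infty\big]\leq1-c.\]
Hence $\sum_j\Eb[e^{aH_j};\sigma_j<\infty]\leq C$. On $\Ic$ the height diverges, so a new candidate follows every cancellation. Thus $\tau_1$ is the last finite $\sigma_j$, and $\Eb[e^{ah(X_{\tau_1})};\Ic]\leq C$. Finally, $h(X_n)\leq h(X_{\tau_1})$ for $n\leq\tau_1$, so Proposition \ref{Cone} converts this into the stated bound.
\end{proof}
\end{lem}

Define $\Ph:=\Pb^0(\cdot\mid D=\infty)$ and write
\[\tau:=\tau_1,\qquad\Delta:=X_\tau,\qquad R:=\max_{n\leq\tau}|X_n|.\]
Under $\Ph$ we have $h(\Delta)\geq h(e_1)$. By the renewal property, under $\Pb(\cdot\mid\Ic)$ the increments of the path between consecutive regeneration times are i.i.d., with the law of $(X_n)_{n\leq\tau}$ under $\Ph$. We call them \emph{blocks}. The law of large numbers and Donsker's theorem, applied as in \cite[Section 2]{bo}, show that $\vartheta(\ell)$ exists and that
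\begin{equation}\label{formulas}
\vartheta=\frac{\Eh[\Delta]}{|\Eh[\Delta]|},\qquad v=\frac{\Eh[\Delta]}{\Eh[\tau]},\qquad\Upsilon=\frac{\Eh[(\Delta-\tau v)(\Delta-\tau v)^T]}{\Eh[\tau]}.
\end{equation}
The second formula gives $v=0$ when $\Eh[\tau]=\infty$, and the third holds when $\Eh[\tau^2]<\infty$.

\begin{lem}\label{Mom}
Let $m\in\{0,1,2\}$ with $m<\gamma(\ell_0)$. Then $U$ can be chosen so that $\Eh[e^{cR}\tau^m]\leq C$ on $U$.
\begin{proof}
The case $m=0$ follows from Lemma \ref{RegTail}, since $\Ph\leq C\Pb(\cdot\cap\Ic)$. Otherwise fix $q\in(m,\gamma(\ell_0))$ and let $L_y$ be the total number of visits to $y$. Given that $y$ is visited, $L_y$ is geometric with quenched mean $G(y,y)$. Thus $\Eh[L_y^q]\leq C$ by (\ref{Gmom}). On $\{R\leq r\}$ we have $\tau\leq\sum_{|y|\leq r}L_y$. By H\"older's inequality,
\[\Eh[\tau^m;\,r-1<R\leq r]\leq Cr^{dm}\,\Ph(R>r-1)^{1-m/q}\leq Ce^{-cr}.\qedhere\]
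\end{proof}
\end{lem}

\section{Smoothness of the velocity}\label{Smo}
In this section we expand the expectations in (\ref{formulas}) as sums over finite objects and differentiate term by term. The classical proof that the percolation probability is smooth (see \cite{ru} and \cite[Section 8.7]{gr}) has the same outline. Here the terms cannot be individual paths, because the length of a block has only finitely many moments.

A \emph{trajectory} is a finite path from $0$ together with the states of the edges incident to its vertices before the last. Call it \emph{irreducible} if it stays in $\{h\geq0\}$, its final time is a candidate, and all earlier candidates have been cancelled by then. By the renewal property, the $\Ph$-probability that the first block is a given irreducible trajectory equals the $\Pb^0$-probability that the walk begins with this trajectory. Indeed, the factor $\Pb^0(D=\infty)$ for the future cancels against the conditioning.

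Given an irreducible trajectory, let $b_n$ be the greatest height of a candidate which has occurred and has not been cancelled by time $n$, with $b_n:=0$ if there is none. Define
\[S(n):=\{X_k:k\leq n,\;h(X_k)\geq b_n\},\qquad\theta_0:=0,\qquad\theta_{j+1}:=\min\{n>\theta_j:X_n\notin S(\theta_j)\}.\]
Strictly between $\theta_j$ and $\theta_{j+1}$ no new vertex is visited and no candidate is created or cancelled. At time $\theta_{j+1}$ the walk either visits a new vertex or cancels a candidate. The final time is therefore $\theta_J$ for some $J\leq CR^d$.

Put $x_j:=X_{\theta_j}$ and $S_j:=S(\theta_j)$. The \emph{skeleton} $s$ of the trajectory consists of $(x_0,\dots,x_J)$ and the edge states. By induction on $j$, it determines the visited set at time $\theta_j$, the uncancelled candidates, and $S_j$. In particular it determines $\Delta=\Delta(s)$ and $R=R(s)$. The irreducible trajectories with skeleton $s$ are exactly the concatenations of open paths which start at $x_j$, stay in $S_j$, and then step to $x_{j+1}$, for $j=0,\dots,J-1$.

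Let $w(s)$ be the $\Pb^0$-probability of the edge states of $s$; it does not depend on $\ell$. Let $F_m(s,\ell)$ be the sum, over trajectories with skeleton $s$, of the quenched probability multiplied by the $m^{\text{th}}$ power of the duration. Then
\begin{equation}\label{expand}
\Eh[f(\Delta)\tau^m]=\sum_sw(s)f(\Delta(s))F_m(s,\ell)
\end{equation}
whenever $f\geq0$ or the left side converges absolutely. Only finitely many skeletons satisfy $R(s)\leq r$. The next lemma is the key estimate.

\begin{lem}\label{Deriv}
For $m\in\{0,1,2\}$, every skeleton $s$, every multi-index $\alpha$ and every $\ell\in\Rb^d$,
\[|\partial_\ell^\alpha F_m(s,\ell)|\leq2\,\alpha!\,\big(CR(s)^{2d+1}\big)^{|\alpha|}F_m(s,\ell).\]
\begin{proof}
Let $P_j$ be the transition matrix restricted to $S_j$, and let $a_j$ be the vector of probabilities of stepping from the vertices of $S_j$ to $x_{j+1}$. Every vertex of $S_j$ is joined by an open path to $x_{j+1}\notin S_j$, so $G_j:=(I-P_j)^{-1}$ exists. If $T$ is the exit time of $S_j$, then for $k=0,1,2$ the quantities $E^\omega_{x_j}[T^k;X_T=x_{j+1}]$ are respectively
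\[(G_ja_j)(x_j),\qquad(G_j^2a_j)(x_j),\qquad\big((I+P_j)G_j^3a_j\big)(x_j).\]
By the Markov property, $F_m(s,\ell)$ is a sum, with non-negative constant coefficients, of products of $J$ such quantities.

We have $G_j(x,y)=\pi(y)Z_{xy}/Z$, where $Z$ is the determinant of the matrix $(\pi(x)\ind_{\{x=y\}}-\cc(x,y))_{x,y\in S_j}$ and $Z_{xy}$ is a cofactor. By the all minors matrix-tree theorem \cite{ch}, $Z$ and $Z_{xy}$ are sums over spanning forests of products of conductances. They are thus polynomials in the conductances with non-negative coefficients and degree at most $|S_j|$. The entries of $P_j$ and $a_j$ have the form $\cc(x,y)/\pi(x)$.

It follows that $F_m$ is a finite sum of products of at most $CR^d$ factors. Each factor is a polynomial in the conductances, with non-negative coefficients and degree at most $CR^d$, or the reciprocal of one.

Replace $\ell$ by $\ell+z$ with $z\in\mathbb{C}^d$ and $|z|\leq\varepsilon R^{-2d-1}$. Each conductance is multiplied by $e^{z\cdot(x+y)}$, where $|x+y|\leq3R$. For small $\varepsilon$, each monomial is therefore multiplied by a number within $C\varepsilon R^{-d}$ of $1$. Since the coefficients are non-negative, the same holds for each polynomial. If $\varepsilon=\varepsilon(d)$ is small enough, $z\mapsto F_m(s,\ell+z)$ is thus holomorphic on this ball and bounded in modulus by $2F_m(s,\ell)$. Cauchy's estimates complete the proof.
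\end{proof}
\end{lem}

Say that a function on an open set is of \emph{Gevrey order $\nu$} if it is infinitely differentiable and its derivatives of order $k$ are bounded by $C^{k+1}(k!)^\nu$ on compact sets, with $C$ depending on the set. This class is closed under sums, products and composition with real-analytic maps.

\begin{thm}\label{Smooth}
Let $d\geq2$ and $p\in(p_c,1)$. The sets $\{\gamma>1\}$ and $\{\gamma>2\}$ are open. The velocity $v$ on $\{\gamma>1\}$, the covariance $\Upsilon$ on $\{\gamma>2\}$ and the direction $\vartheta$ on $\Rb^d\setminus\{0\}$ are infinitely differentiable, and of Gevrey order $2d+2$.
\begin{proof}
Let $m\in\{0,1,2\}$ with $m<\gamma(\ell_0)$, and let $f$ be a polynomial of degree at most two. By Lemma \ref{Deriv} and (\ref{expand}), for $|\alpha|=k$, $r\geq0$ and $\ell\in U$,
\[\sum_{s:R(s)>r}w(s)\,|f(\Delta(s))|\,|\partial^\alpha_\ell F_m(s,\ell)|\leq C^{k+1}k!\;\Eh\big[R^{(2d+1)k+2}\tau^m;\,R>r\big].\]
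By Lemma \ref{Mom}, the right side tends to $0$ as $r\to\infty$, uniformly on $U$. Every differentiated series in (\ref{expand}) therefore converges uniformly, and $\Eh[f(\Delta)\tau^m]$ is infinitely differentiable in the interior of $U$. Taking $r=0$ and using Lemma \ref{Mom} again bounds its derivatives of order $k$ by
\[C^{k+1}k!\,\big((2d+1)k+2\big)!\leq C'^{\,k+1}(k!)^{2d+2}.\]
We have $\Eh[\tau]\geq1$ and $h(\Eh[\Delta])\geq h(e_1)$. By (\ref{formulas}), the claimed regularity holds near $\ell_0$, which was arbitrary.

If $\gamma(\ell_0)>1$ then $v\neq0$ on $U$, so $\gamma\geq1$ on $U$. Since $\gamma(a\ell)=\gamma(\ell)/a$ for $a>0$, it follows that $\gamma>1$ in the interior of $U$. Hence $\{\gamma>1\}$ is open, and so is its dilate $\{\gamma>2\}$.
\end{proof}
\end{thm}

The expansion also gives information where the mean regeneration time is infinite.

\begin{cly}\label{Cont}
The velocity is continuous at every $\ell_0\neq0$ with $\gamma(\ell_0)\neq1$. If $\gamma(\ell_0)=1$, it is continuous at $\ell_0$ if and only if $v(\ell_0)=0$.
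\begin{proof}
By (\ref{expand}), $\Eh[\tau]$ is a sum of non-negative continuous functions of $\ell$, so it is lower semicontinuous. If $v(\ell_0)=0$ then $\Eh[\tau]=\infty$ at $\ell_0$, and so $\Eh[\tau]\to\infty$ as $\ell\to\ell_0$. Since $\Eh[\Delta]$ is bounded on $U$, we get $v(\ell)\to0$. The remaining assertions follow from Theorem \ref{Smooth} and the fact that $v=0$ on $\{\gamma<1\}$.
\end{proof}
\end{cly}

\section{The critical bias in two dimensions}\label{Pla}
In this section $d=2$ and $\ell=\ell_0$, so that $h(x)=\ell\cdot x$. As observed in \cite{frha}, a planar trap is bounded by two dual paths which separate as they recede from its bottom. We construct traps of depth $n$ whose probability is at least $ce^{-2n}/n$ at the critical bias. The mouth of such a trap is wide, but the walk can leave only by passing around one of its two ends, so the mean sojourn is still of order at least $e^{2n}$. The divergence of $\sum 1/n$ then plays the role of the divergent geometric series in \cite{bo}.

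\subsection{The time spent in traps}
Let $\Cc^+(x)$ be the cluster of $x$ formed by the open edges with both endpoints in $\{h\geq h(x)\}$. For $B\geq1$, let $\Tc_B(x,z)$ be the event that $\Cc^+(x)$ is finite and contains an open path from $x$ to $z$ whose vertices $y$ satisfy
\[\sum_ye^{-2h(y-x)}\leq B.\]
Note that $G(z,z)=\infty$ when $z\notin\Cc_\infty$.

\begin{lem}\label{Trap}
On $\Tc_B(x,z)$ we have $G(z,z)\geq ce^{2h(z-x)}$ and $P^\omega_x(X\text{ visits }z)\geq e^{-C\sqrt B}$.
\begin{proof}
We first find a finite set $V\supset\Cc^+(x)$ such that the open edges leaving $V$ have total conductance $\cc(\partial V)\leq Ce^{2h(x)}$. If no open edge leaves $\Cc^+(x)$, take $V=\Cc^+(x)$. Otherwise, each open edge leaving $\Cc^+(x)$ meets the line $\{h=h(x)\}$. Let $q_1,q_2$ be the two extreme meeting points. Join them in $\{h\geq h(x)\}$ by a curve which runs along these two edges and through $\Cc^+(x)$. Close this curve using the other three sides of the rectangle with base $[q_1,q_2]$ which extends a distance $r$ in the direction $-\ell$. Let $V$ consist of $\Cc^+(x)$ and the vertices off the curve about which its winding number is non-zero.

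Suppose that an open edge $\{y,y'\}$ with $y\in V$ and $y'\notin V$ does not meet the three sides. If $y\in\Cc^+(x)$, then the edge enters the rectangle through its base, so the winding number at $y'$ is $\pm1$. If $y\notin\Cc^+(x)$, then the edge misses the whole curve, so the winding numbers at $y$ and $y'$ agree. Both cases contradict $y'\notin V$. Every open edge leaving $V$ thus meets one of the three sides, and
\[\cc(\partial V)\leq Ce^{2h(x)}\big(1+(1+|q_1-q_2|)e^{-2r|\ell|}\big).\]
Taking $r$ large gives the required set. The first claim follows from $G(z,z)\geq\pi(z)/\cc(\partial V)$.

For the second claim, replace $V$ by its intersection with the open cluster of $z$. The function $u(y):=P^\omega_y(X\text{ visits }z)$ is positive and superharmonic on this cluster. Divide the inequality $\sum_{y'}\cc(y,y')(u(y)-u(y'))\geq0$ by $u(y)$ and sum over $y\in V$. Using $(\log a-\log b)^2\leq(a-b)^2/(ab)$, we get
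\[\sum_{\{y,y'\}\subset V}\cc(y,y')\big(\log u(y)-\log u(y')\big)^2\leq\cc(\partial V).\]
The path in the definition of $\Tc_B(x,z)$ has resistance at most $CBe^{-2h(x)}$, and $u(z)=1$. By the Cauchy-Schwarz inequality, $|\log u(x)|^2\leq CB$.
\end{proof}
\end{lem}

The next lemma bounds the mean regeneration time from below by a sum over traps.

\begin{lem}\label{Lower}
For every $B\geq1$ there is $C_B<\infty$ such that
\[\Theta_B:=\sum_{z\in\Zb^2}e^{2h(z)}\Pr(\Tc_B(0,z))\leq C_B\,\Eh[\tau].\]
\begin{proof}
Recall that $L_z$ is the total number of visits to $z$. For integers $M,N\geq1$ we claim that
\begin{equation}\label{upper}
\Eb\Big[\sum_{z:h(z)\leq N}L_z\wedge M\Big]\leq CM+CN\,\Eh[\tau].
\end{equation}
Off $\Ic$ the sum is at most $M$ times the size of the cluster of $0$. On $\Ic$, the vertices visited before $\tau_1$ contribute at most $CM$ in expectation, by Lemma \ref{RegTail}. Only the first $N/h(e_1)$ blocks can meet $\{h\leq N\}$. This proves (\ref{upper}).

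Let $T_k$ be the first time at which the height is at least $k$ and put $y_k:=X_{T_k}$, so that $k\leq h(y_k)<k+|\ell|$. Fix $m\geq1$, set $M:=\lceil e^{2m}\rceil$, and define
\[Y:=\sum_{k=1}^N\sum_ze^{2h(z-y_k)}\ind_{\{T_k<\infty,\;h(z-y_k)\leq m,\;\Tc_B(y_k,z),\;X\text{ visits }z\text{ at or after }T_k\}}.\]
The probability $P^\omega_0(T_k<\infty,y_k=x)$ depends only on edges with an endpoint in $\{h<k\}$. When $h(x)\geq k$, it is therefore independent of $\Tc_B(x,z)$. Since $\Pb(T_k<\infty)\geq\Pr(\Ic)$, the strong Markov property and Lemma \ref{Trap} give
\[\Eb[Y]\geq N\,\Pr(\Ic)\,e^{-C\sqrt B}\sum_{z:h(z)\leq m}e^{2h(z)}\Pr(\Tc_B(0,z)).\]

For fixed $z$, the non-zero terms of the sum over $k$ are comparable to $e^{2(h(z)-k)}$. Their sum is thus at most $C$ times the largest of them. By Lemma \ref{Trap}, this is at most $C(G(z,z)\wedge M)\ind_{\{L_z>0\}}$. Given that it is positive, $L_z$ is geometric with quenched mean $G(z,z)$, or infinite. Hence
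\[\Eb[Y]\leq C\,\Eb\Big[\sum_{z:h(z)\leq N+m+|\ell|}L_z\wedge M\Big].\]
Combine these bounds with (\ref{upper}), divide by $N$, and let $N\to\infty$ and then $m\to\infty$.
\end{proof}
\end{lem}

\subsection{Constructing traps at the critical bias}
Call a dual edge \emph{dual-open} if the edge which it crosses is closed. The dual-open edges form a subcritical percolation with parameter $1-p$. Let $\xi$ be its inverse correlation length, viewed as a norm on $\Rb^2$, and put
\[\Kc:=\{t\in\Rb^2:t\cdot x\leq\xi(x)\text{ for all }x\}.\]
By \cite[Section 1.2]{frha}, $\lambda_c(e)=\inf\{\xi(x)/(x\cdot e):x\cdot e>0\}$. Equivalently, $\gamma(\ell)=1$ if and only if $\ell\in\partial\Kc$.

We use the renewal structure of Ornstein-Zernike theory, due to Campanino and Ioffe \cite{caio}, in the form with cone points given in \cite[Sections 2 and 3]{caiove}. For independent percolation it reads as follows. The pieces are the irreducible components of a cluster between consecutive cone points.

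\begin{prp}[\cite{caio,caiove}]\label{OZ}
Let $t\in\partial\Kc$. There are $\delta_0,c>0$ and a probability measure $Q$ on a countable set of pieces with the following properties, where $\Yc:=\{x:t\cdot x\geq\delta_0|x|\}$.
\begin{enumerate}[(i)]
\item A piece $\varpi$ is a finite connected subgraph of $\Zb^2$ with marked vertices $0$ and $\zeta(\varpi)\neq0$. It is contained in $\Yc\cap(\zeta(\varpi)-\Yc)$.
\item Under $Q$, the vector $\zeta$ has an exponential moment and is not supported on a line through the origin.
\item Distinct finite sequences of pieces have distinct concatenations $\varpi_1\circ\dots\circ\varpi_k$. In percolation with parameter $1-p$, the probability that the cluster of $0$ equals this concatenation is at least $c\prod_{i=1}^ke^{-t\cdot\zeta(\varpi_i)}Q(\varpi_i)$.
\end{enumerate}
\end{prp}

From now on suppose that $\gamma(\ell)=1$, and apply this with $t:=-\ell\in\partial\Kc$. Let $\varpi_1,\varpi_2,\dots$ be i.i.d.\ with law $Q$. We also write $Q$ and $E_Q$ for their joint law and expectation. Put $\zeta_k:=\zeta(\varpi_k)$ and let $\phi$ be a linear form of norm one with $E_Q[\phi(\zeta_1)]=0$. Define
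\[s_k:=t\cdot(\zeta_1+\dots+\zeta_k),\qquad N:=\min\{k:s_k\geq n\},\qquad\Xi_n:=\sum_{k=1}^N|\zeta_k|^2e^{-(n-s_k)^+}.\]
By (i), $s_k-s_{k-1}\geq\delta_0|\zeta_k|\geq\delta_0$, and $\varpi_k$ has diameter at most $C|\zeta_k|$.

Sharp asymptotics for a pair of dual clusters in a coordinate direction are obtained in \cite{caiolo}. We need only a lower bound, and we get it by confining each cluster to its own half-plane.

\begin{lem}\label{Wall}
For every sufficiently large $A$ there are $B_0,c>0$ such that, for all large $n$,
\[Q\big(\varpi_1\circ\dots\circ\varpi_N\subset\{\phi\leq A\},\;\Xi_n\leq B_0\big)\geq cn^{-1/2}.\]
\begin{proof}
Put $Y_k:=A-\phi(\zeta_1+\dots+\zeta_k)$ and $r_k:=\max_{x\in\varpi_k}|\phi(x)|$. Let $\sigma:=\min\{k\geq1:r_k>Y_{k-1}\}$. On $\{\sigma>k\}$ the concatenation of the first $k$ pieces lies in $\{\phi\leq A\}$, and $Y_0,\dots,Y_k\geq0$. The walk $Y$ is centred, with positive finite variance. By the classical persistence estimate (see \cite[Section XII.7]{fe}),
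\begin{equation}\label{pers}
Q(\sigma>k)\leq Ck^{-1/2}.
\end{equation}

For the matching lower bound we perturb the harmonic function $y$, in the spirit of \cite{dewa}. Let $f(y):=y+e^{-ay}-b$, with $a>0$ small and $b\geq1$. For $y\geq0$,
\[E_Q[f(y-\phi(\zeta_1))]=f(y)+\eta e^{-ay},\qquad\eta:=E_Q[e^{a\phi(\zeta_1)}]-1>0,\]
while
\[E_Q[f(y-\phi(\zeta_1));\,r_1>y]\leq E_Q[2r_1+e^{ar_1};\,r_1>y]\leq Ce^{-2ay}.\]
Hence $E_Q[f(y-\phi(\zeta_1));r_1\leq y]\geq f(y)$ for all $y\geq y_0$, where $y_0$ does not depend on $b$. Take $b:=y_0+1$, so that $f\leq0$ on $[0,y_0]$. Then $f(Y_k)^+\ind_{\{\sigma>k\}}$ is a submartingale. Since $f(y)^+\leq y$ for $y\geq0$, we get $E_Q[Y_k;\sigma>k]\geq1$ whenever $A\geq b+1$. By optional stopping and (\ref{pers}),
\[E_Q[Y_k^2;\,\sigma>k]\leq A^2+CE_Q[\sigma\wedge k]\leq Ck^{1/2}.\]
The Cauchy-Schwarz inequality now gives $Q(\sigma>k)\geq ck^{-1/2}$. As $N\leq\lceil n/\delta_0\rceil$, it follows that $Q(\sigma>N)\geq c_1n^{-1/2}$ for some $c_1>0$.

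It remains to control $\Xi_n$. Let $k_0:=\lfloor\varepsilon n\rfloor$, with $\varepsilon>0$ so small that $Q(s_{k_0}>n/2)\leq e^{-cn}$. On $\{s_{k_0}\leq n/2\}$ we have $N>k_0$, and the first $k_0$ terms of $\Xi_n$ sum to at most $1$ for large $n$. For $a\in(0,1]$,
\[e^{-(n-s_k)^+}\leq e^{-a(n-s_{k-1})}e^{at\cdot\zeta_k},\qquad\sum_{k\leq N}e^{-a(n-s_{k-1})}\leq C.\]
Taking $a$ small, we see that the remaining terms of $\Xi_n$ have total conditional expectation at most $C$, given the first $k_0$ pieces. By Markov's inequality and (\ref{pers}),
\[Q(\sigma>N,\,\Xi_n>B_0)\leq e^{-cn}+\frac{C}{(B_0-1)\sqrt n}.\]
This is at most $c_1n^{-1/2}/2$ when $B_0$ and $n$ are large.
\end{proof}
\end{lem}

We now join two such clusters to form a trap.

\begin{prp}\label{Div}
If $\gamma(\ell)=1$ then $\Theta_B=\infty$ for some $B$.
\begin{proof}
Fix $A\geq2$ large enough for Lemma \ref{Wall} to apply to both $\phi$ and $-\phi$. The form $\phi$ is not proportional to $t$. We can thus choose dual vertices $a_0,b_0$ in the strip $\{0\leq t\cdot x\leq|t|\}$ with $\phi(a_0)\leq-A-2$ and $\phi(b_0)\geq A+2$.

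Consider the event that the dual cluster $\Wc$ of $a_0$ is the translate by $a_0$ of a concatenation as in Lemma \ref{Wall}. The bound $\Xi_n\leq B_0$ gives $s_N\leq n+|t|\sqrt{B_0}$. By Proposition \ref{OZ}(iii), this event has probability at least $ce^{-n}n^{-1/2}$. The same holds for the analogous event for the dual cluster $\Wc'$ of $b_0$, with $-\phi$ in place of $\phi$. On these events
\[\Wc\subset(a_0+\Yc)\cap\{\phi\leq-2\},\qquad\Wc'\subset(b_0+\Yc)\cap\{\phi\geq2\}.\]
They depend on disjoint sets of edges, so both occur with probability at least $ce^{-2n}/n$.

Fix a self-avoiding dual path $\beta$ from $a_0$ to $b_0$ whose other vertices avoid the two regions just displayed. To obtain one, take two steps in the direction $e_1$ from each endpoint, and join the resulting vertices inside $\{t\cdot x<0\}$.

The outer boundary of $\Wc$ is a circuit $\Gamma$ of open edges which surrounds $\Wc$. Each of its edges crosses a dual edge incident to $\Wc$ (see \cite[Section 11.2]{gr}). It lies in $\{\phi<0\}$, so $b_0$ is outside it. Only the first edge of $\beta$ is incident to $\Wc$. Hence $\beta$ crosses $\Gamma$ exactly once, at a deterministic edge $e$.

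Modify the configuration by making $\beta$ dual-open. This involves a fixed finite set of edges, so the set of modified configurations also has probability at least $ce^{-2n}/n$. In each of them $\Gamma\setminus\{e\}$ is open, and $\Wc\cup\beta\cup\Wc'$ is dual-open.

Both $\Wc$ and $\Wc'$ reach $\{t\cdot x\geq n\}$. For large $n$, we can therefore extend $\beta$ through them to a simple dual-open curve which has its ends on the line $\{t\cdot x=n\}$ and otherwise lies in $\{t\cdot x<n\}$. This curve divides the half-plane $\{t\cdot x<n\}$ into a bounded and an unbounded component. It is crossed exactly once by $e$, so one endpoint $z$ of $e$ lies in the bounded component.

Follow $\Gamma$ from $z$, away from $e$, and stop just before its first vertex in $\{t\cdot x\geq n\}$. Such a vertex exists because $\Gamma$ surrounds $\Wc$. Let $x$ be a vertex of this open path which maximises $t\cdot x$. Then $n-|t|\leq t\cdot x<n$, and the part of the path between $x$ and $z$ lies in $\{h\geq h(x)\}$. Open edges cannot cross the curve, so $\Cc^+(x)$ lies in the bounded component and is finite.

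Each vertex of $\Gamma$ is a corner of a unit square centred at a vertex of $\Wc$. The $k^{\text{th}}$ piece has at most $C|\zeta_k|^2$ vertices $w$, and they satisfy $t\cdot w\leq s_k+|t|$. Summing over the vertices $y$ of the path between $x$ and $z$ gives
\[\sum_ye^{-2h(y-x)}\leq C\sum_{k=1}^N|\zeta_k|^2e^{-2(n-s_k)^+}\leq CB_0=:B.\]
Thus $\Tc_B(x,z)$ occurs. Since $h(z-x)\geq n-C$, we have shown that, for all large $n$,
\[\sum_{z\in e}\;\sum_{x:\,n-|t|\leq t\cdot x<n}e^{2h(z-x)}\Pr(\Tc_B(x,z))\geq\frac cn.\]
By translation invariance, $\sum_xe^{2h(z-x)}\Pr(\Tc_B(x,z))=\Theta_B$ for each $z$. Each $x$ appears above for at most $|t|+1$ values of $n$. Summing over $n$ gives $\Theta_B=\infty$.
\end{proof}
\end{prp}

Combining these results identifies the ballistic phase in the plane exactly.

\begin{thm}\label{Crit}
Let $d=2$ and $p\in(1/2,1)$. Then $v(\ell)=0$ whenever $\gamma(\ell)=1$. Consequently $v$ is continuous on $\Rb^2\setminus\{0\}$, and for $\ell\neq0$ it is non-zero if and only if $\ell$ lies in the interior of $\Kc$.
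\begin{proof}
If $\gamma(\ell)=1$ then $\Eh[\tau]=\infty$ by Lemma \ref{Lower} and Proposition \ref{Div}. Hence $v(\ell)=0$ by (\ref{formulas}). Continuity follows from Corollary \ref{Cont}. The last claim holds because $\{\gamma>1\}$ is the interior of $\Kc$ with the origin removed.
\end{proof}
\end{thm}

\end{document}
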